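\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prp}[Def]{Proposition}
\newtheorem{Lemma}[Def]{Lemma}
\newcommand{\Proof}{\noindent{\em Proof. }}
\newcommand{\QED}{\hfill\rule{2mm}{2.25mm}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

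\title{Open Sets of Metrics without Dirac Minimizers\\
on All Spin Manifolds of Dimension at Least Six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed connected spin manifold of dimension $n\geq6$ carries a non-empty $C^2$-open set of metrics for which the spinorial Yamabe problem has no minimizer. In the conformal classes of these metrics, the normalized first Dirac eigenvalue has the same infimum as on the round sphere and does not attain it. We also give a pointwise condition on the Weyl tensor under which a minimizer does exist.
\end{abstract}

\section{Introduction}
Witten's proof of the positive mass theorem~\cite{W} ties an asymptotically flat manifold to the Dirac operator on its conformal compactification. Finster and Kraus~\cite{FK} made this connection quantitative by estimating the Witten spinor in terms of the lowest Dirac eigenvalue of the compactification. The best lower bound for this eigenvalue which holds for all conformal factors is the invariant studied in~\cite{Lott,Hi,Baer,A1}. For the conformal Laplacian, the corresponding invariant is strictly smaller than that of the sphere unless the manifold is conformally round. Aubin~\cite{Au} derived this from the Weyl tensor and Schoen~\cite{Sch} from the positive mass theorem, and it is the reason why the Yamabe problem has a minimizer.

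The spinorial Yamabe problem asks whether the same holds for the Dirac operator. The strict inequality again yields a minimizer~\cite{A2}. It is known if the metric is flat near a point and has a suitable mass endomorphism there~\cite{AHM}, which is a generic condition among such metrics if the $\alpha$-invariant vanishes~\cite{ADHH}. Further examples are given in~\cite{IX}. The general question is listed as open in~\cite{WZ,WX}. Even if exceptional conformal classes exist, one could hope that the strict inequality holds generically, or that it is forced by suitable topology. We show that in dimension at least six neither is the case.

To state our results, let $(M^n,g)$ be a closed connected spin manifold with Dirac operator~$\D$. We write $\lambda_1^\pm$ for the positive and the negative eigenvalue closest to zero and set
\[ \lambda^\pm(g)=\inf_{\tilde g\in[g]}|\lambda_1^\pm(\tilde g)|\,\vol(M,\tilde g)^{1/n},\qquad \Lambda=\frac n2\,\vol(S^n)^{1/n}. \]
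One always has $\lambda^\pm(g)\leq\Lambda$. The Euler--Lagrange equation is
\begin{equation}\label{eq}
\D\psi=\pm|\psi|^{p-2}\psi,\qquad p=\frac{2n}{n-1},
\end{equation}
and we call $\int_M|\psi|^p$ the {\em energy} of a solution.

\begin{Thm}\label{main}
On every closed connected spin manifold of dimension $n\geq6$ there is a non-empty set of metrics, open in the $C^2$-topology, with the following properties.
\begin{description}
\item[(i)] For either sign, equation~\eqref{eq} has no non-zero solution of energy at most $\Lambda^n$.
\item[(ii)] $\lambda^+(g)=\lambda^-(g)=\Lambda$, and neither infimum is attained.
\end{description}
\end{Thm}
There is no assumption on the topology or on the spin structure, and harmonic spinors are allowed. In particular, the supremum over conformal classes considered in~\cite{ADH2} is attained on an open set when the $\alpha$-invariant vanishes. The preprint~\cite{SX} claims the strict inequality for all metrics in dimension $n\geq6$ which are not locally conformally flat. Theorem~\ref{main} shows that this claim is not correct.

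The local reason is that the Weyl tensor $W$ typically {\em raises} the energy of a concentrating spinor, in contrast to the scalar case. Our computation also shows when it lowers the energy, and thus gives a spinorial version of Aubin's theorem. We write $\gamma_a$ for Clifford multiplication by an orthonormal basis and $|W|^2=\sum W_{abcd}^2$.

\begin{Thm}\label{aubin}
Let $n\geq6$. Suppose that at some point there is a unit spinor $\Phi$ with
\begin{equation}\label{crit}
3\sum_{c,d}\Big|\sum_{a,b}W_{abcd}\,\gamma_a\gamma_b\Phi\Big|^2\;<\;4\,|W|^2 .
\end{equation}
Then $\lambda^\pm(g)<\Lambda$, and \eqref{eq} has a solution of energy $\lambda^\pm(g)^n$.
\end{Thm}
This applies for example to every non-flat manifold with a parallel spinor. On the other hand, the left side of~\eqref{crit} equals $6|W|^2$ wherever the first Pontryagin form vanishes.

The proof of Theorem~\ref{main} must control solutions on all length scales. After the preliminaries of Section~\ref{sec2}, we show in Section~\ref{sec3} that a perturbation of the Euclidean metric with $n-2$ reflection symmetries raises the energy to second order. Section~\ref{sec4} transfers this to concentrating solutions and proves Theorem~\ref{aubin}. In Section~\ref{sec5} we construct on any manifold a metric whose Weyl tensor has no zeros and almost has these symmetries. In Section~\ref{sec6} we add rapid oscillations which respect the symmetries. Each of them multiplies the energy of non-concentrating solutions by a definite factor. Section~\ref{sec7} combines these results.

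Several ingredients have well-known models. Second variations in transverse traceless directions were used for the scalar equation in~\cite{AM,Br}, and perturbation theory for~\eqref{eq} was developed in~\cite{Is,IX}. Excluding minimizers by a blow-up analysis follows the strategy of~\cite{Dr}, and adding oscillations on successively finer scales goes back to Nash~\cite{Nash}.

We finally comment on the limits of Theorem~\ref{main}. Some restriction on the dimension is necessary. For $n=3$, every metric is a $C^2$-limit of metrics which are conformally flat near a point, so that $\min(\lambda^+,\lambda^-)<\Lambda$ on a $C^2$-dense set by~\cite{AHM,ADHH}. We do not settle the dimensions four and five, and we make no claim about solutions of energy larger than $\Lambda^n$.

\section{The Nonlinear Dirac Equation}\label{sec2}
From now on $n\geq6$. We set $q=\frac{2n}{n+1}$ and $\jy=(1+|y|^2)^{1/2}$, and $(.,.)$ is the real part of the $L^2$-product. Constants $c_n,C_n>0$ depend only on $n$. Replacing Clifford multiplication by its negative changes the sign of $\D$ and affects none of our arguments. We therefore write all equations with the plus sign, but statements about solutions refer to both signs. Equation~\eqref{eq} and the quantities $\|\psi\|_p$, $\|\D\psi\|_q$ and $(\D\psi,\psi)$ are conformally invariant.

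We use the following known results.
\begin{description}
\item[(a)] \cite{Hi,A1,AGHM} One has $0<\lambda^\pm(g)\leq\Lambda$, with equality for the round sphere, and
\begin{equation}\label{quot}
\lambda^\pm(g)=\inf\Big\{\frac{\|\D\psi\|_q^2}{|(\D\psi,\psi)|}\;:\;\pm(\D\psi,\psi)>0\Big\}.
\end{equation}
\item[(b)] \cite{A2} If $\lambda^\pm(g)<\Lambda$, then \eqref{eq} has a solution of energy $\lambda^\pm(g)^n$.
\item[(c)] \cite{BMW} A non-zero solution of~\eqref{eq} in $L^p(\R^n)$ has energy at least $\Lambda^n$. Equality holds exactly for the {\em bubbles}, which are the translates and dilates of
\begin{equation}\label{bubble}
U(y)=n^{\frac{n-1}{2}}\jy^{-n}(1-y\cdot)\Phi,\qquad|\Phi|=1.
\end{equation}
They correspond to Killing spinors of constant length on the round sphere.
\item[(d)] \cite{ADH1} Call a metric {\em $\D$-minimal} if its space of harmonic spinors has the least dimension among all metrics on $M$. Such metrics are $C^\infty$-dense.
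\end{description}
We put $\lambda(g)=\min(\lambda^+(g),\lambda^-(g))$. By~\eqref{quot}, every non-zero solution has energy at least $\lambda(g)^n$.

In Theorem~\ref{main}, part (i) implies part (ii). Indeed, $\lambda^\pm=\Lambda$ follows from~(b). If a metric attained the infimum, then by~\eqref{quot} and the equality case of H\"older's inequality its first eigenspinor would have constant length. A multiple of it would be a solution of energy $\Lambda^n$.

\begin{Lemma}\label{inverse}
For every $\psi\in W^{1,q}$ there is a harmonic spinor $\eta$ with $\|\psi-\eta\|_p\leq2\lambda(g)^{-1}\|\D\psi\|_q$.
\end{Lemma}
\Proof By duality, the $L^p$-distance of $\psi$ from $\ker\D$ is the supremum of $(\D\varphi,\psi)$ over all $\varphi$ with $\|\D\varphi\|_q=1$. Now polarize the inequality $|(\D\psi,\psi)|\leq\lambda(g)^{-1}\|\D\psi\|_q^2$. \QED

We next express the Dirac operator in a frame (cf.~\cite{BG}). Let $E_a=\sum_bE_{ba}\partial_b$ be a frame on a subset of $\R^n$ with $\det E>0$, and consider the metric for which it is orthonormal. If spinors are written in this frame as $\psi=(\det E)^{1/2}u$, Koszul's formula turns the Dirac operator into
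\begin{equation}\label{DE}
\D_E=\sum_a\gamma_a\big(E_a+\tfrac12\dv E_a\big)+\theta_E,\qquad
\theta_E=\frac18\sideset{}{'}\sum_{a,b,c}\la[E_a,E_b],E_c\ra\,\gamma_a\gamma_b\gamma_c .
\end{equation}
Here the divergence is Euclidean, the scalar product is that of the new metric, and a prime means that the indices of the $\gamma$-matrices are distinct. Equation~\eqref{eq} becomes $\D_Eu=\rho|u|^{p-2}u$ with $\rho=(\det E)^{1/(n-1)}$. Its solutions are the critical points of
\[ I_E(u)=\frac12(\D_Eu,u)-\frac1p\int\rho|u|^p , \]
and the energy $\int\rho|u|^p$ of a solution equals $2nI_E(u)$. The same applies to a background metric $g$, a positive $g$-symmetric endomorphism field $E$ and the metric $g(E^{-1}.,E^{-1}.)$. In this case
\begin{equation}\label{DEg}
\D_E=\sum_a\gamma_a\nabla_{Ee_a}+\frac12(\dv E)\cdot
+\frac14\sideset{}{'}\sum_{a,b,c}g\big(E^{-1}(\nabla_{Ee_a}E)e_b,e_c\big)\,\gamma_a\gamma_b\gamma_c .
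\end{equation}

Let $L$ be the linearization of $u\mapsto\D u-|u|^{p-2}u$ at a bubble $U$. As an operator from $\dot W^{1,q}(\R^n)$ to $L^q(\R^n)$, it is a compact perturbation of the isomorphism $\D$ and thus Fredholm. The following fact is known~\cite{Is}, and we include the short argument.

\begin{Lemma}\label{nondeg}
The solutions $w\in L^p(\R^n)$ of $Lw=0$ form the tangent space to the manifold of bubbles.
\end{Lemma}
\Proof We pass to the unit sphere, where the point singularity is removable. After normalizing, $|U|=1$, $\nabla_XU=-\frac12X\cdot U$ and
\[ \D w=\frac n2w+\frac{n}{n-1}fU\qquad\text{with}\quad f=\re\la w,U\ra . \]
Hence $\re\la\D w,U\ra=\frac{n(n+1)}{2(n-1)}f$ and $\re\la\D^2w,U\ra=\frac{n^2(n+3)}{4(n-1)}f$. The Lichnerowicz formula gives
\[ \nabla^*\nabla f=\re\la\D^2w,U\ra-\frac{n(n-1)}4f+\frac n4f-\re\la\D w,U\ra=nf . \]
So $f$ is a first spherical harmonic. Subtracting from $w$ the variation of $U$ under a conformal vector field, we can arrange that $f=0$. Then $w$ is a Killing spinor orthogonal to $U$, which corresponds to a variation of $\Phi$. \QED

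\section{The Second Variation at a Bubble}\label{sec3}
Every bubble satisfies $|U|\leq C\jy^{1-n}$ and $|\partial U|\leq C\jy^{-n}$, and differentiating~\eqref{bubble} gives
\begin{equation}\label{stress}
\re\la\gamma_a\partial_bU+\gamma_b\partial_aU,\,U\ra=\frac2n\,\delta_{ab}|U|^p .
\end{equation}
Let $\cH$ be the space of smooth fields $H$ of symmetric matrices on $\R^n$ with $|H|\leq C\jy^2$ and $|\partial H|\leq C\jy$. We set
\begin{align*}
\kappa(H)&=\tr H^2-\frac{(\tr H)^2}{n-1},\qquad
\theta(H)=-\frac14\sideset{}{'}\sum_{a,b,c}(H\,\partial_aH)_{cb}\,\gamma_a\gamma_b\gamma_c,\\
\cR(H)&=\sum_{a,b}H_{ab}\gamma_a\partial_bU+\frac12(\dv H)\cdot U-\frac{\tr H}{n-1}|U|^{p-2}U,\\
Q^0_U(H)&=\frac1{4n}\int\kappa(H)|U|^p+\frac12\big(\theta(H)U,U\big).
\end{align*}
Since $n\geq6$, we have $\jy^{2-n}\in L^q$ and $\jy^{5-2n}\in L^1$. Thus $\cR(H)\in L^q$, and the integrals converge. For compactly supported $H$, formulas~\eqref{DEg} and~\eqref{stress} show that for $E=1+tH$,
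\begin{equation}\label{taylor}
I_E(U)=\frac{\Lambda^n}{2n}+t^2Q^0_U(H)+O(t^3),\qquad
\D_EU-\rho|U|^{p-2}U=t\,\cR(H)+O(t^2).
\end{equation}

\begin{Def}
If $w\in L^p$ solves $Lw=-\cR(H)$, the {\bf second variation} is
\[ Q_U(H)=Q^0_U(H)+\tfrac12\big(\cR(H),w\big). \]
\end{Def}
Since $L$ is symmetric, this does not depend on the choice of $w$.

\begin{Lemma}\label{positive}
For every $H\in\cH$ the equation $Lw=-\cR(H)$ is solvable, and $Q_U(H)$ does not change if an affine function of $y$ is added to $H$. Suppose that $H$ is invariant under the reflections in $n-2$ mutually orthogonal hyperplanes through the center of $U$. Then $Q_U(H)\geq0$, with equality only if the linearized Weyl tensor of $H$ vanishes identically.
\end{Lemma}
\Proof We may assume that $U$ is given by~\eqref{bubble}. First let $H$ have compact support. We regard it as an endomorphism field on the round sphere with metric $|U|^{4/(n-1)}dy^2$, on which $U$ is a Killing spinor of length one. We decompose $H=T+H'$, where $T$ is trace-free and divergence-free and $H'$ is tangent to the orbit of diffeomorphisms and conformal changes. As $\nabla_XU$ is a multiple of $X\cdot U$, formula~\eqref{DEg} shows that $U$ solves the equation for $1+tT$ up to an error $O(t^2)$. It also shows that the $t^2$-coefficient of $I_{1+tT}(U)$ is
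\begin{equation}\label{TT}
\frac1{4n}\int_{S^n}|T|^2+\frac12\int_{S^n}\la\theta\cdot U,U\ra ,
\end{equation}
where $\theta$ is a three-form built naturally from $T$ and $\nabla T$.

Applying a family of diffeomorphisms and conformal changes, we obtain $E_t=1+tH+O(t^2)$ and $u_t=U+tw+O(t^2)$ with $I_{E_t}(u_t)=I_{1+tT}(U)$, and $u_t$ solves its equation up to $O(t^2)$. The last statement means that $Lw=-\cR(H)$. By~\eqref{taylor}, the first variation of $I_E(u)$ at $(1,U)$ vanishes in both variables. Hence the $t^2$-coefficient of $I_{E_t}(u_t)$ is
\[ Q_U^0(H)+(\cR(H),w)+\tfrac12(Lw,w)=Q_U(H). \]
We conclude that $Q_U(H)$ equals~\eqref{TT}.

If $H$ is invariant under the reflections, so are $T$ and $\theta$. In the Euclidean trivialization, the last integrand in~\eqref{TT} is a radial function times
\begin{equation}\label{cliff}
\la(1+y)\theta(1-y)\Phi,\Phi\ra=\la(\theta-y\theta y+2\,y\wedge\theta)\Phi,\Phi\ra .
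\end{equation}
The integral therefore has the form $\la\Theta\cdot\Phi,\Phi\ra$, where $\Theta$ is a sum of constant forms of degree three and four which is invariant under the reflections. Such a form cannot contain any of the $n-2$ normal directions, and so $\Theta=0$. Thus $Q_U(H)=\frac1{4n}\int|T|^2$.

For general $H$ we use the fields $\zeta_kH$ with radial cutoff functions $\zeta_k=\zeta(y/k)$. They satisfy the bounds of $\cH$ uniformly, so $\cR(\zeta_kH)\to\cR(H)$ in $L^q$. Since $L$ has closed range, the equation for $w$ is solvable and $Q_U(\zeta_kH)\to Q_U(H)$. An affine field is the symmetrized gradient of a quadratic vector field $X$. Adding the symmetrized gradient of $\zeta_kX$ to $\zeta_kH$ preserves the uniform bounds and does not change $T$. This proves the invariance under affine terms.

Finally, in the symmetric case $Q_U(H)=\lim\frac1{4n}\int|T_k|^2\geq0$. If the limit is zero, then $H$ is a distributional limit of the fields $\zeta_kH-T_k$, whose linearized Weyl tensors vanish. \QED

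For an algebraic Weyl tensor $W$ we put $(H_W)_{ab}=\frac16\sum W_{acbd}\,y_cy_d$. Thus $1+H_W$ is to second order an orthonormal frame, in normal coordinates, of a metric with curvature $W$ at the origin.

\begin{Lemma}\label{weyl}
For the bubble~\eqref{bubble} one has $\cR(H_W)=0$ and
\[ Q_U(H_W)=c_n\Big(3\sum_{c,d}\Big|\sum_{a,b}W_{abcd}\gamma_a\gamma_b\Phi\Big|^2-4|W|^2\Big). \]
\end{Lemma}
\Proof The field $H_W$ is trace-free and divergence-free, and $H_Wy=0$. This gives $\cR(H_W)=0$. By the Bianchi identity,
\[ \theta(H_W)=\frac1{96}\sideset{}{'}\sum W_{cgdh}W_{abdf}\,y_fy_gy_h\,\gamma_a\gamma_b\gamma_c . \]
Let $P=\sum'W_{abef}W_{cdef}\gamma_a\gamma_b\gamma_c\gamma_d$, which is Clifford multiplication by a multiple of the first Pontryagin form. Using the Bianchi identity again, the averages of $|H_W|^2$ and of $y\wedge\theta(H_W)$ over the unit sphere are
\[ \frac{|W|^2}{24\,n(n+2)}\qquad\text{and}\qquad-\frac{P}{64\,n(n+2)} . \]
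Now $\la\theta U,U\ra$ is $|U|^p/n$ times~\eqref{cliff}, and the terms $\theta-y\theta y$ are odd in $y$. Therefore
\[ Q_U(H_W)=\frac{2|W|^2-3\la P\Phi,\Phi\ra}{192\,n^2(n+2)}\int|y|^4|U|^p . \]
It remains to note that $\sum_{c,d}|\sum_{a,b}W_{abcd}\gamma_a\gamma_b\Phi|^2=2|W|^2-\la P\Phi,\Phi\ra$. \QED

\section{The Energy of Concentrating Solutions}\label{sec4}
We now show that $Q_U$ governs the energy of actual solutions. Since our metrics will oscillate rapidly, the frames are allowed to converge only weakly.

\begin{Def}\label{profile}
Let $s_j\to0$ and $R_j=s_j^{-12/25}$. Frames $E_j=1+s_jH_j$ on the balls $|y|<R_j$ have the {\bf profile} $(H,d)$, with $H\in\cH$ and a constant $d\geq0$, if
\[ |H_j|\leq C\jy^2,\quad|\dv H_j|\leq C\jy,\quad|H_j-H_j^t|\leq Cs_j\jy^4,\quad|\theta_{E_j}|\leq Cs_j^2\jy^3, \]
and if, in the sense of distributions,
\[ H_j\to H,\quad s_j^{-1}(H_j-H_j^t)\to0,\quad s_j^{-2}\theta_{E_j}\to\theta(H),\quad\kappa(H_j)\to\kappa(H)+d . \]
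Here $\dv H_j$ is the divergence of the columns.
\end{Def}

\begin{Lemma}\label{approx}
In this situation, let $U_j\to U$ be bubbles and $v_j=\zeta(y/R_j)U_j$, where $\zeta$ is supported in the unit ball and equals one for $|y|\leq\frac12$. Then
\begin{align}
I_{E_j}(v_j)&=\frac{\Lambda^n}{2n}+s_j^2\Big(Q^0_U(H)+\frac{d\,\Lambda^n}{4n}+o(1)\Big),\label{app1}\\
\D_{E_j}v_j-\rho_j|v_j|^{p-2}v_j&=s_jr_j+o(s_j)\quad\text{in }L^q,\label{app2}
\end{align}
where $|r_j|\leq C\jy^{2-n}$ and $r_j\to\cR(H)$ weakly.
\end{Lemma}
\Proof On the ball we have $s_j\jy^2\leq Cs_j^{1/25}$, and so
\[ \rho_j=1+s_j\frac{\tr H_j}{n-1}-s_j^2\frac{\kappa(H_j)}{2(n-1)}+o\big(s_j^2\jy^4\big). \]
The cutoff contributes $O(R_j^{-(n-1)/2})=o(s_j)$ to~\eqref{app2}, and the other terms are read off from~\eqref{DE}. It contributes $O(R_j^{-n})=o(s_j^2)$ to~\eqref{app1}, because Clifford multiplication by $\nabla\zeta$ is skew. By~\eqref{stress},
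\[ \re\la\D_{E_j}U_j,U_j\ra=\Big(1+\frac{s_j}n\tr H_j\Big)|U_j|^p+\la\theta_{E_j}U_j,U_j\ra+\frac{s_j}2\sum_{a,b}(H_j-H_j^t)_{ba}\re\la\gamma_a\partial_bU_j,U_j\ra . \]
The terms with $\tr H_j$ cancel in $I_{E_j}$. After division by $s_j^2$, the remaining corrections are bounded by $C\jy^{5-2n}$, and we can pass to the weak limit. \QED

\begin{Prp}\label{blowup}
Let $g_j$ be metrics on $M$ with $\lambda(g_j)\geq\Lambda/2$, and let $\psi_j$ solve
\[ \D\psi_j=(1-m_j)|\psi_j|^{p-2}\psi_j,\qquad\int_M(1-m_j)|\psi_j|^p\leq\Lambda^n, \]
with functions $m_j\geq0$ tending to zero uniformly. Suppose that there are charts in which metrics conformal to $g_j$ have orthonormal frames with profile $(H,d)$. Suppose also that in these charts and frames
\begin{description}
\item[(i)] $\int_{|y|<2}|\psi_j|\,dy$ is bounded away from zero,
\item[(ii)] every harmonic spinor satisfies $\sup_{|y|<R_j}|\eta|\leq\mu_j\|\eta\|_{L^p(M)}$, where $\mu_j^q=o(s_j^2)$.
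\end{description}
Then $Q_U(H)+d\Lambda^n/4n\leq0$ for some bubble $U$.
\end{Prp}
\Proof We pass to subsequences freely and often drop the index $j$. Let $\cN(\psi)=(1-m)|\psi|^{p-2}\psi$, and let $I$ be the functional with derivative $\D\psi-\cN(\psi)$. Then $I(\psi_j)\leq\Lambda^n/2n$.

{\em Step 1: Choice of the bubble.} By interior elliptic estimates, $\psi_j$ is locally bounded in $W^{1,q}$ in the chart. Its weak limit $U$ is non-zero by~(i), solves~\eqref{eq} and has energy at most $\Lambda^n$. By~(c) it is a bubble. As no energy is left over, $\|\psi_j-\zeta(y/R_j)U\|_{L^p(M)}\to0$. We fix test spinors $\varphi_i\in C_0^\infty(\R^n)$ such that the functionals $(.,\varphi_i)$ form a basis of the dual of $\ker L$. By Lemma~\ref{nondeg} and the inverse function theorem, there are bubbles $U_j\to U$ with $(\psi_j-v_j,\varphi_i)=0$, where $v_j$ is as in Lemma~\ref{approx}.

Put $\sigma=\int m|v|^p$. Since $q<2$, we have $\|m|v|^{p-1}\|_q\leq\sigma^{1/q}=o(\sigma^{1/2})$. Therefore
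\begin{equation}\label{Iv}
\begin{split}
\D v-\cN(v)&=s\,r_j+o(s+\sigma^{1/2})\quad\text{in }L^q,\\
I(v)&=\frac{\Lambda^n}{2n}+\frac\sigma p+s^2\Big(Q^0_U(H)+\frac{d\Lambda^n}{4n}+o(1)\Big).
\end{split}
\end{equation}

{\em Step 2: The harmonic part.} By Lemma~\ref{inverse} we can write $\psi=v+\eta+w$ with $\D\eta=0$ and
\begin{equation}\label{wD}
\|w\|_p\leq C\|\D w\|_q\longrightarrow0 .
\end{equation}
Let $t=\|w\|_p+s+\sigma^{1/2}$. By~(ii), $\int|v|^{p-1}|\eta|\leq C\mu\|\eta\|_p$. Using $(\cN(\psi),\eta)=0$ and the monotonicity of $\cN$, we get
\[ c\|\eta\|_p^p\leq\big(\cN(\psi)-\cN(v+w),\eta\big)\leq C\big(\mu+\|w\|_p^{p-1}\big)\|\eta\|_p . \]
Hence $\|\eta\|_p^{p-1}\leq C(\mu+\|w\|_p^{p-1})=o(t)$ and $\|\eta\|_p^p=o(t^2)$. By H\"older's inequality,
\[ \big\||v|^{p-2}\eta\big\|_q\leq C\mu^{\frac{p-2}{p-1}}\|\eta\|_p\leq C\mu+o(\|w\|_p)=o(t). \]
It follows that $v'=v+\eta$ satisfies $\cN(v')=\cN(v)+o(t)$ in $L^q$ and $I(v')=I(v)+o(t^2)$. Moreover, $(w,\varphi_i)=-(\eta,\varphi_i)=o(t)$.

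{\em Step 3: The size of $w$.} As $2<p<3$, the error in linearizing $\cN$ is at most $C|w|^{p-1}$. Since $v'\to U$ in $L^p$, we obtain
\begin{equation}\label{lin}
\D w=Vw-s\,r_j+o(t)\quad\text{in }L^q(M),
\end{equation}
where $V$ is the potential in $L=\D-V$, extended by zero outside the chart. Suppose that $(s+\sigma^{1/2})/t\to0$. The local weak limit $z$ of $w/t$ then satisfies $Lz=0$ and $(z,\varphi_i)=0$, so $z=0$. As $V$ is bounded and lies in $L^n$, Rellich's theorem gives $Vw/t\to0$ in $L^q$. Then~\eqref{wD} and~\eqref{lin} imply $\|w\|_p=o(t)$, a contradiction.

We may thus redefine $t=s+\sigma^{1/2}$ and assume that $s/t\to b\in[0,1]$. The sequence $w/t$ is bounded in $L^p$ and converges in $L^1_{\rm loc}$ to a solution $z$ of $Lz=-b\,\cR(H)$.

{\em Step 4: The energy.} Expanding both $I(v'+w)$ and the identity $I'(v'+w)w=0$ around $v'$, we find
\[ I(\psi)=I(v')+\tfrac12\big(\D v'-\cN(v'),w\big)+O(\|w\|_p^p)=I(v)+\tfrac s2(r_j,w)+o(t^2). \]
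Since $r_j$ is dominated by a fixed $L^q$-function, $(r_j,w/t)\to(\cR(H),z)$. Together with~\eqref{Iv}, this gives
\[ 0\;\geq\;\lim\frac{I(\psi_j)-\Lambda^n/2n}{t^2}=\frac{(1-b)^2}p+b^2\Big(Q_U(H)+\frac{d\Lambda^n}{4n}\Big). \]
The claim follows. \QED

\noindent{\em Proof of Theorem~\ref{aubin}.} After a conformal change, the Ricci tensor vanishes at the given point. In normal coordinates divided by $\eps$ we then have a symmetric frame $E=1+\eps^2H_W+O(\eps^3|y|^3)$, with the corresponding estimate for $\partial E$. These frames have profile $(H_W,0)$ with $s=\eps^2$ and $R=\eps^{-24/25}$. Let $v=\zeta(y/R)U$ with $U$ as in~\eqref{bubble}, and put $r=\D_Ev-\rho|v|^{p-2}v$. Since $\cR(H_W)=0$, we have $r=O(\eps^3\jy^{3-n})$ for $|y|\leq R/2$, and $r=O(R^{-n})$ for $R/2\leq|y|\leq R$. In particular,
\[ A:=\int\rho|v|^p=\Lambda^n+O(\eps^3),\qquad B:=(r,v)=O(\eps^3). \]
The first-order Taylor remainder of $|x|^q$ is at most $C\min(|x|^{q-2}|\Delta x|^2,|\Delta x|^q)$. Using the first bound for $|y|\leq R/2$ and the second one elsewhere, we get for $\psi=(\det E)^{1/2}v$
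\[ \|\D\psi\|_q^q=\int\rho^{1-q}|\D_Ev|^q=A+qB+O\big(\eps^6R^2+R^{-30/7}\big)=A+qB+o(\eps^4). \]
Also $(\D\psi,\psi)=A+B$. Hence~\eqref{quot} and~\eqref{app1} give
\[ \lambda^\pm(g)^n\leq A+nB+o(\eps^4)=2nI_E(v)+o(\eps^4)=\Lambda^n+2n\eps^4Q_U(H_W)+o(\eps^4). \]
By Lemma~\ref{weyl} and~\eqref{crit}, this is less than $\Lambda^n$ for small $\eps$. Now apply~(b). \QED

\section{A Metric with Almost Symmetric Weyl Tensor}\label{sec5}
Let $\cS$ be the closed cone of those algebraic Weyl tensors which are invariant under the reflections in some $n-2$ mutually orthogonal hyperplanes.

\begin{Lemma}\label{hprinciple}
For every $\delta>0$ there is a $\D$-minimal metric $g_0$ on $M$ whose Weyl tensor satisfies $\dist(W,\cS)<\delta|W|$ at every point.
\end{Lemma}
\Proof For a unit vector $\xi$ and a symmetric tensor $S$ on $\xi^\perp$, let $W(\xi,S)$ be the Weyl part of the Kulkarni--Nomizu product of $S$ and $\xi\otimes\xi$. It depends only on the trace-free part of $S$, and it is invariant under the reflections along $\xi$ and along the eigenvectors of $S$. Thus it lies in $\cS$. If $S$ is trace-free and $e_1,e_2\perp\xi$ are orthonormal, its sectional curvatures on the planes $\xi\wedge e_i$ and $e_1\wedge e_2$ are
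\begin{equation}\label{sect}
\frac{n-3}{n-2}\,S(e_i,e_i)\qquad\text{and}\qquad-\frac{S(e_1,e_1)+S(e_2,e_2)}{n-2}.
\end{equation}
In particular, $W(\xi,S)=0$ only if $S$ is a multiple of the identity of $\xi^\perp$.

Let $W_1$ be the Weyl tensor of $S^3\times\R^{n-3}$, whose tangent space we split as $T'\oplus T''$. The tensor $W_1$ is a positive multiple of the identity on $\Lambda^2T'$ and on $\Lambda^2T''$, and a negative multiple on $T'\wedge T''$. We claim that $W_1\neq W(\xi,S)$ for all $\xi$ and $S$. Otherwise $W_1$ is invariant under the reflection along $\xi$, which forces $\xi$ to lie in one of the two factors. Choosing $e_1,e_2$ in the same factor, the three numbers in~\eqref{sect} would all be positive, which is impossible.

We choose a Morse function $f$ on $M$, and a metric $g$ for which neighborhoods of disjoint closed balls around the critical points are isometric to open subsets of $S^3\times\R^{n-3}$. Away from the critical points let $\xi=\nabla f/|\nabla f|$. We now construct two symmetric tensor fields $A,B$ on $\xi^\perp$ whose trace-free parts are everywhere linearly independent.

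For $m\geq3$, the bundle $\mathrm{Sym}^2(TS^{m-1})$ has two pointwise independent sections. For $m\geq4$ this follows from general position. For $m=3$ the bundle is trivial, being the sum of a trivial line and a plane bundle with even Euler number. We trivialize $T'$ and $T''$ on the balls and take such sections $A',B'$ and $A'',B''$ over their unit spheres. Writing $\xi=\xi'+\xi''$, we set on the punctured balls
\[ A=\vartheta(|\xi'|)\,A'\big(\xi'/|\xi'|\big)+\vartheta(|\xi''|)\,A''\big(\xi''/|\xi''|\big), \]
and similarly for $B$. Here $\vartheta$ vanishes near $0$ and equals one on $[\frac12,1]$. Every non-trivial linear combination $S$ of $A$ and $B$ is non-zero and has a kernel in $\xi^\perp$, so the trace-free parts are independent. Moreover, $S$ has $n-2$ orthogonal eigenvectors in $\xi^\perp$, each lying in $T'$ or in $T''$. The reflections along them preserve $W_1$, $\xi$ and $S$. Hence
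\begin{equation}\label{inball}
0\neq W_1+W(\xi,S)\in\cS\qquad\text{for all }S\in\mathrm{span}(A,B).
\end{equation}
The bundle of trace-free symmetric tensors on $\xi^\perp$ has rank at least $n+2$. By general position, $A$ and $B$ extend over the complement of the balls with independent trace-free parts.

Let $\chi$ be a cutoff function which vanishes near the critical points and equals one outside the balls, and consider the metrics
\[ g+\frac{2K\chi}{N^2|\nabla f|^2}\,S_N,\qquad S_N=\cos(Nf)A+\sin(Nf)B . \]
For fixed $K$ they tend to $g$ in $C^1$ as $N\to\infty$, and their Weyl tensors are $W_g+K\chi W(\xi,S_N)+O(1/N)$. We choose $K$ so large that $|W_g|<\frac\delta8K|W(\xi,S_N)|$ outside the balls, for all $N$ (we may assume $\delta<1$). Inside the balls, the leading term lies in $\cS$ and is bounded away from zero, by~\eqref{inball} and compactness. The required inequality thus holds for large $N$. It is an open condition, so by~(d) we can make the metric $\D$-minimal. \QED

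We next choose directions in which the metric can oscillate without cancelling the Weyl tensor. For $i\geq3$, let $\cL_i$ be the space of Weyl parts of the Kulkarni--Nomizu products of $dy_i\otimes dy_i$ with symmetric tensors $T$ on the $(y_1,y_2)$-plane.

\begin{Lemma}\label{direction}
The map from $T$ to $\cL_n$ is injective. For every unit tensor $W\in\cS$ there are orthonormal coordinates in which $W$ is invariant under $y_i\mapsto-y_i$ for $i=3,\ldots,n$, and $\dist(W,\cL_n)\geq c_n$.
\end{Lemma}
\Proof Suppose that the product of $T$ with $dy_n^2$ plus the product of $T'$ with $dy_{n-1}^2$ has no Weyl part. Then it is the product of the metric with a symmetric tensor $Z$. The planes $e_i\wedge e_j$ with $i,j\geq3$ give $Z_{ii}+Z_{jj}=0$, and thus $Z_{ii}=0$ for $i\geq3$. The components on $e_a\wedge e_3$ with $a=1,2$ show that $Z$ vanishes on the $(y_1,y_2)$-plane. The components on $e_a\wedge e_n$ and $e_a\wedge e_{n-1}$ then give $T=T'=0$. This proves injectivity and $\cL_{n-1}\cap\cL_n=0$. So $W$ has distance at least $c_n$ from one of these two spaces, and we exchange $y_{n-1}$ and $y_n$ if necessary. \QED

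At each point of $(M,g_0)$ we apply this lemma to a unit tensor in $\cS$ closest to $W/|W|$. We take Fermi coordinates about a small hypersurface orthogonal to the last axis. Covering $M$ by finitely many small balls and making them disjoint, we obtain open {\em cells} $\Omega_l$ with the following properties.
\begin{description}
\item[(C1)] The cells are disjoint, their union $\Omega$ has full measure, and their closures cover $M$.
\item[(C2)] Near $\overline{\Omega_l}$ there are coordinates $x$ with $g_0=dx_n^2+g_{x_n}$ and $|(g_0)_{ab}-\delta_{ab}|<\delta$.
\item[(C3)] On $\overline{\Omega_l}$ the components of $W/|W|$ differ by at most $C_n\delta$ from those of a constant unit Weyl tensor, which is invariant under the reflections of $x_3,\ldots,x_n$ and has distance at least $c_n$ from $\cL_n$.
\end{description}

\section{Oscillations of the Lapse Function}\label{sec6}
We call a metric $g$ {\em admissible} if it is $\D$-minimal, agrees with $g_0$ outside a compact subset of $\Omega$, and on each cell has the form $a^2dx_n^2+g_{x_n}$ with a positive lapse function $a$. We denote by $\nu$ the unit vector field in the direction of $\partial/\partial x_n$. The oscillations will be modelled on the function
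\[ F(t_1,t_2)=\cos t_1+\cos t_2+\cos(t_1+t_2). \]
It has mean zero, and its Hessian vanishes nowhere because the three cosines have no common zero.

We fix a small amplitude $0<\tau\leq c_n$ and a function $\chi=\chi_0^{80}$ with $\chi_0\in C_0^\infty(\Omega,[0,1])$, and we set
\[ f=\tau\chi F(Nx_1,Nx_2),\qquad E=1+f\,\nu\otimes\nu,\qquad g_N=g(E^{-1}.,E^{-1}.). \]
This changes only the lapse function. Since $\nu$ is orthogonal to a foliation, the three-form in~\eqref{DEg} vanishes, and
\begin{equation}\label{lapse}
\D_E=\D_g+f\,\nu\cdot\nabla_\nu+\tfrac12\dv(f\,\nu\otimes\nu)\cdot .
\end{equation}
Since $\nu(x_1)=\nu(x_2)=0$, the last term is bounded uniformly in $N$. The function $\rho=(1+f)^{1/(n-1)}$ converges weakly to
\[ \rho_\chi(x)=\frac1{4\pi^2}\int_{[0,2\pi]^2}\big(1+\tau\chi(x)F(t)\big)^{\frac1{n-1}}dt . \]
By strict concavity, $1-C_n\tau^2\leq\rho_\chi\leq1$, and on the set $\{\chi=1\}$ this function is a constant $\rho_*<1$. Thus in the limit the operator is unchanged, but the nonlinearity is weakened. This is what raises the energy.

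We consider two kinds of sequences of equations $\D_iu=\rho_i|u|^{p-2}u$, each with the energy $\int\rho_i|u|^p$.
\begin{description}
\item[(A)] $\D_i=\D_g$ and $\rho_i=\rho_{\chi_i}$, where on every compact subset of $\Omega$ eventually $\chi_i=1$. We put $\rho_\infty=\rho_*$.
\item[(B)] Equation~\eqref{eq}, written on the background $g$ as in~\eqref{DEg}, for metrics $g_N'$ with $\|g_N'-g_N\|_{C^2(g)}\leq N^{-10}$. Here $\chi$ is fixed and $N=N_i\to\infty$. We put $\rho_\infty=\rho_\chi$.
\end{description}

\begin{Lemma}\label{compact}
Let $g$ be admissible. For large $i$ one has $\dim\ker\D_i=\dim\ker\D_g$, and $\|\eta\|_\infty\leq C\|\eta\|_p$ on $\ker\D_i$ with $C$ independent of $i$. Let $u_i\neq0$ be solutions whose energies are at most $\Lambda^n$ and converge to $e$. Then for a subsequence one of the following holds.
\begin{description}
\item[(i)] $u_i$ converges weakly to a non-zero solution of $\D_gu=\rho_\infty|u|^{p-2}u$ with $\int\rho_\infty|u|^p\leq e$.
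\item[(ii)] There are points $\pp_i$ and scales $\eps_i\to0$ with
\begin{equation}\label{conc}
\eps_i^{-\frac{n+1}2}\int_{B(\pp_i,\eps_i)}|u_i|\geq c_n ,
\end{equation}
and $e\geq\Lambda^n-C_n\tau$. In case {\rm(A)}, the points $\pp_i$ converge to a point outside $\Omega$.
\end{description}
\end{Lemma}
\Proof In both cases $\D_i=\D_g+\sum(h_i)_{ab}\gamma_a\nabla_b+k_i$, where $|h_i|\leq C_n\tau$, the fields $\dv h_i$ and $k_i$ are bounded, and $h_i,k_i\to0$ weakly. The Calder\'on--Zygmund inequality and a partition of unity give
\begin{equation}\label{CZ}
\|\nabla u\|_r\leq C_n\|\D_iu\|_r+C\|u\|_r\qquad\text{for }r=q\text{ and }r=2n,
\end{equation}
because the term with $h_i$ can be absorbed for small $\tau$. Here and below, $C$ may depend on $g$ and, in case (B), on $\chi$, but not on $i$. If $u_i\to u$ weakly in $W^{1,q}$, we write $h_i\nabla u_i=\dv(h_iu_i)-(\dv h_i)u_i$ and use Rellich's theorem. This shows that $\D_iu_i\to\D_gu$ weakly.

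By~\eqref{CZ} with $r=2n$ and interpolation, elements of $\ker\D_i$ which are bounded in $L^p$ are bounded in $W^{1,2n}$. They therefore subconverge uniformly to elements of $\ker\D_g$. Since $\dim\ker\D_i\geq\dim\ker\D_g$ by $\D$-minimality, the dimensions agree for large $i$, and every $\eta\in\ker\D_g$ is a uniform limit of spinors $\eta_i\in\ker\D_i$.

Next, $\|u_i\|_p$ is bounded away from zero. Otherwise $\hat u_i=u_i/\|u_i\|_p$ satisfies $\D_i\hat u_i\to0$ in $L^q$ along a subsequence, and it converges weakly to some $\eta\in\ker\D_g$. Applying~\eqref{CZ} to $\hat u_i-\eta_i$ shows that the convergence is strong in $L^p$. Then
\[ 0=\big(\rho_i|\hat u_i|^{p-2}\hat u_i,\eta_i\big)\longrightarrow\int\rho_\infty|\eta|^p>0, \]
a contradiction.

By~\eqref{CZ}, the $u_i$ are bounded in $W^{1,q}$. We may assume that they converge weakly and almost everywhere to a spinor $u$. As $\rho_i\to\rho_\infty$ weakly, $u$ solves the limit equation, and truncating $|u_i|^p$ shows that $\int\rho_\infty|u|^p\leq e$. If $u\neq0$, we are in case~(i).

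Suppose that $u=0$, so that $\|u_i\|_q\to0$. Then~\eqref{CZ} and the Sobolev inequality give $\|u_i\|_p\leq C_n\|u_i\|_p^{p-1}+o(1)$. Hence $\|u_i\|_p\geq c_n$ and $\|\nabla u_i\|_q\leq C_n$ for large $i$. We now use Hedberg's argument~\cite{He}. For $r\leq r_0(g)$, the value $|u_i(x)|$ is at most the mean of $|u_i|$ over $B(x,r)$ plus $C_nr\,\mathcal M(x)$, where $\mathcal M$ is the local maximal function of $|\nabla u_i|$. Let $m_i$ be the supremum of the left side of~\eqref{conc} over all balls of radius at most $r_0$. Optimizing in $r$ yields
\[ |u_i|\leq C_n\,m_i^{\frac2{n+1}}\mathcal M^{q/p}+C\|u_i\|_1 . \]
Taking $L^p$-norms gives $m_i\geq c_n$. This proves~\eqref{conc}, and $\eps_i\to0$ because $\|u_i\|_1\to0$.

In normal coordinates at $\pp_i$, the spinors $\eps_i^{(n-1)/2}u_i(\eps_iy)$ subconverge weakly to some $\tilde u\neq0$ in $\dot W^{1,q}(\R^n)$. By the same weak convergence argument as above,
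\[ \D\tilde u+\sum\tilde h_{ab}\gamma_a\partial_b\tilde u=\tilde\rho\,|\tilde u|^{p-2}\tilde u,\qquad|\tilde h|+|\tilde\rho-1|\leq C_n\tau,\qquad\int\tilde\rho|\tilde u|^p\leq e . \]
Thus $\D\tilde u$ differs from $|\tilde u|^{p-2}\tilde u$ by at most $C_n\tau\|\tilde u\|_p^{p-1}$ in $L^q$. Inserting this in the inequality $\Lambda|(\D\tilde u,\tilde u)|\leq\|\D\tilde u\|_q^2$, which is~(a) for the sphere, we get $e\geq\Lambda^n-C_n\tau$. If in case (A) the points $\pp_i$ converged to a point of $\Omega$, then $\tilde h=0$ and $\tilde\rho=\rho_*$. By scaling and~(c), this would give $e\geq\rho_*^{1-n}\Lambda^n>\Lambda^n$, which is excluded. \QED

The scaling just used also shows that in case (A), alternative (i) implies
\begin{equation}\label{gain}
e\;\geq\;\rho_*^{1-n}\,\lambda(g)^n .
\end{equation}

\begin{Prp}\label{iterate}
There are admissible metrics $g$ with $\lambda(g)$ arbitrarily close to $\Lambda$.
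\end{Prp}
\Proof Fix $\tau$, let $g$ be admissible and put $e_0=\min\big(\rho_*^{(1-n)/2}\lambda(g)^n,\,\Lambda^n-2C_n\tau\big)$, with $C_n$ as in Lemma~\ref{compact}~(ii). By case (A) of that lemma and~\eqref{gain}, there is $\chi$ such that $\D_gu=\rho_\chi|u|^{p-2}u$ has no non-zero solution of energy at most $e_0$. By case (B), the same is true for equation~\eqref{eq} on $(M,g_N)$ if $N$ is large, and $g_N$ is admissible. Hence $\lambda(g_N)^n\geq e_0$ by~(b).

The number $\rho_*<1$ depends only on $n$ and $\tau$. Starting from $\lambda(g_0)>0$, we therefore reach $\lambda^n\geq\Lambda^n-2C_n\tau$ in finitely many steps. Since $\tau$ is arbitrarily small, the claim follows. \QED

\section{Non-Existence of Solutions of Low Energy}\label{sec7}
We now prove Theorem~\ref{main}. One further oscillation will push the energy of all non-concentrating solutions above $\Lambda^n$, and the concentrating ones will be excluded by Proposition~\ref{blowup}. Assume that the theorem is false. Then every $C^2$-neighborhood of every metric contains a metric for which~\eqref{eq} has a non-zero solution of energy at most $\Lambda^n$.

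\medskip\noindent{\em Step 1: Selection of solutions.} For a large integer $j$ let $\delta=\tau=1/j$. We choose $g_0$ and the cells as in Section~\ref{sec5}. By Proposition~\ref{iterate} there is an admissible metric $g$ with $\rho_*^{1-n}\lambda(g)^n>\Lambda^n$. We take functions $\chi_i$ as in (A) which equal one on $\supp(g-g_0)$. There are two possibilities.
\begin{description}
\item[(A)] For infinitely many $i$, the equation $\D_gu=\rho_{\chi_i}|u|^{p-2}u$ has a non-zero solution of energy at most $\Lambda^n$. By~\eqref{gain} and Lemma~\ref{compact}, a subsequence concentrates in the sense of~\eqref{conc} at points outside $\supp(g-g_0)$.
\item[(B)] For some $\chi=\chi_i$ there is no such solution. By our assumption, there are metrics $g_N'$ as in (B) carrying non-zero solutions of energy at most $\Lambda^n$. By Lemma~\ref{compact}, a subsequence concentrates. Applying that lemma to the solutions given by~(b), we also see that $\lambda(g_N')\geq\Lambda/2$ for large $N$.
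\end{description}
We write $O_j$ for bounds whose constants may depend on $g_0$, the cells, $g$, $\tau$ and, in case (B), on $\chi_0$. They do not depend on the member of the concentrating sequence. For each $j$ we select a single member, with center $\pp$, scale $\eps$ and frequency $N$. We take it so far out in the sequence that each of the finitely many quantities $O_j(\eps^c)$ and $O_j(N^{-c})$ with $c>0$ occurring below tends to zero as $j\to\infty$.

From now on all limits refer to $j\to\infty$, and we pass to subsequences freely. We shall apply Proposition~\ref{blowup}. In case (A) we take $g_j=g$ and $m_j=1-\rho_{\chi_i}$, and in case (B) we take $g_j=g_N'$ and $m_j=0$. It remains to construct the charts.

\medskip\noindent{\em Step 2: The scales.} In case (B) we set
\[ k=N\eps,\qquad\ell=\max(\eps,1/N),\qquad
\alpha=\begin{cases}\tau\chi(\pp)&\text{if }\chi_0(\pp)\geq\ell^{1/26},\\0&\text{otherwise.}\end{cases} \]
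In case (A) we set $k=\alpha=0$, $f=0$ and $\ell=\eps$. With $\omega=|W_{g_0}(\pp)|>0$ we define
\[ s=\eps^2\omega+\alpha\,\frac{\eps^2}{\ell^2}\longrightarrow0,\qquad\beta=\lim\frac{\eps^2\omega}s\in[0,1]. \]
Note that $1/\omega=O_j(1)$, and that $\eps/\ell=\min(1,k)$ in case (B).

We choose a cell whose closure contains $\pp$, and a metric $\hat g$ conformal to $g$ which agrees with $g$ at $\pp$ and has vanishing Ricci tensor there. The conformal factor is chosen with all derivatives $O_j(1)$. Let $y$ be normal coordinates of $\hat g$ at $\pp$, divided by $\eps$. As axes we take $\nu$ and the orthonormalization of $\partial/\partial x_1,\ldots,\partial/\partial x_{n-1}$. We work on the ball $|y|\leq2R$ with $R=s^{-12/25}$, whose radius in $M$ is $O_j(\eps^{1/25})$. Unless stated otherwise, derivatives refer to $y$.

If $\pp\in\supp(g-g_0)$, then $\alpha=\tau$, so that $O_j(\eps^2)=o(s)$ and $\beta=0$. Otherwise $W_g(\pp)=W_{g_0}(\pp)$. In either case, (C2) and (C3) show that $\eps^2W_g(\pp)/s\to\beta W$, where $W$ is a unit Weyl tensor which is invariant under the reflections of $y_3,\ldots,y_n$ and does not lie in $\cL_n$. Hence the symmetric orthonormal frame $1+Y$ of $\eps^{-2}\hat g$ satisfies
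\begin{equation}\label{Y}
|\partial^mY|\leq Cs\jy^{2-m}\quad(m\leq2),\qquad Y/s\to\beta H_W\quad\text{in }C^2_{\rm loc}.
\end{equation}
The components $\hat\nu$ of the unit normal in this frame tend to $e_n$ uniformly, and $\partial^m\hat\nu=O_j(\eps^m)$.

On the ball, $\chi_0$ varies by $O_j(\ell^{1/25})$. Since $\chi=\chi_0^{80}$, we have in case (B) the following alternative.
\begin{itemize}
\item If $\alpha=0$, then $\chi$ and its first two derivatives with respect to $x$ are $O_j(\ell^3)$.
\item If $\alpha>0$, then $\tau\chi=\alpha(1+o(1))$, and $\partial^m(\tau\chi)=O_j(\alpha\,\eps^m\ell^{-m/26})$ for $m=1,2$.
\end{itemize}
If $\alpha>0$, the phases satisfy, for $i=1,2$,
\begin{equation}\label{phase}
\partial(Nx_i)=k\,(dy_i+o(1)),\qquad\partial^2(Nx_i)=O_j(k\eps).
\end{equation}

\medskip\noindent{\em Step 3: The case that $k$ is bounded.} Let $k\to k_\infty$, and let $G$ be the coefficient matrix of $g_j$, multiplied by the same conformal factor as $\eps^{-2}\hat g$. For $\alpha=0$ we have $\partial^mf=O_j(\eps^m\ell)$ for $m\leq2$, which is negligible. For $\alpha>0$, the above estimates give $\partial f=O(\alpha\eps/\ell)=o(\sqrt s)$ and, uniformly on the ball,
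\[ \partial^2f=\alpha k^2\,(\mathrm{Hess}\,F)(Nx_1,Nx_2)+o(s), \]
where the Hessian is regarded as a tensor on the $(y_1,y_2)$-plane. In $\partial^2G$, all terms in which a derivative falls on $\hat\nu$, all products of $f$ and $Y$ and their derivatives, and the contribution of $g_N'-g_N$ are $o(s)$. We conclude that $G\to1$, $\partial G=o(\sqrt s)$ and $|\partial^2G|\leq Cs$ on the ball. Moreover, $\partial^2G/s\to-2\,\partial^2H$ locally uniformly, where
\begin{equation}\label{H}
H=\beta H_W+(1-\beta)\,\varphi(y_1,y_2)\,e_n\otimes e_n .
\end{equation}
Here $\varphi$ vanishes to first order at the origin, and for some $t\in\R^2$,
\[ \mathrm{Hess}\,\varphi=\max(1,k_\infty^2)\,(\mathrm{Hess}\,F)\big(t+k_\infty(y_1,y_2)\big). \]

We now change coordinates by a quadratic polynomial so that $G(0)=1$ and $\partial G(0)=0$. Its linear part tends to the identity and its quadratic part is $o(\sqrt s)$. Since $R\sqrt s\to0$, it is $C^1$-close to the identity on $|y|\leq R$, and it changes $\partial^2G$ by $o(s)$. By Taylor's formula, the symmetric frames $G^{-1/2}=1+sH_j$ satisfy $|H_j|\leq C|y|^2$ and $|\partial H_j|\leq C|y|$, and $H_j\to H$ in $C^1_{\rm loc}$. By~\eqref{DEg} they have the profile $(H,0)$.

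The linearized Weyl tensor of $H$ at the origin is $\beta W+(1-\beta)W'$ with $W'\in\cL_n$. Here $W'\neq0$, by Lemma~\ref{direction} and because $\mathrm{Hess}\,F$ has no zeros. As $W\notin\cL_n$, the linearized Weyl tensor is non-zero.

\medskip\noindent{\em Step 4: The case $k\to\infty$.} Now $\ell=\eps$, $s=\eps^2\omega+\alpha$ and $|f|\leq Cs$. By~\eqref{phase}, and since $F^2$ has mean $\frac32$,
\begin{equation}\label{osc}
f/s\to0,\qquad(f/s)^2\to\tfrac32(1-\beta)^2\qquad\text{weakly}.
\end{equation}
For $\alpha=0$ this holds because $f=O_j(\eps^3)$ and $\beta=1$. For $g_N$ we use the frame
\[ E=(1+Y)(1+f\hat\nu\hat\nu^t)=1+sH_j \]
and check Definition~\ref{profile}. By~\eqref{Y} and~\eqref{osc}, $|H_j|\leq C\jy^2$ and $H_j\to\beta H_W$ weakly. The derivative of $f$ along $\nu$ falls only on $\chi$ and is $o(s)$, so that $|\dv H_j|\leq C\jy$. Furthermore,
\[ s^{-1}(H_j-H_j^t)=(f/s)\,[Y/s,\hat\nu\hat\nu^t] \]
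is $O(\jy^2)$ and tends to zero weakly.

To compute $\theta_E$, we apply~\eqref{lapse} with the background $\eps^{-2}\hat g$ and take the part of degree three. If $\Gamma_{bc}$ are the connection forms of the frame $1+Y$, this gives
\[ \theta_E=\theta_{1+Y}+\frac f4\sideset{}{'}\sum_{a,b,c}\hat\nu_a\,\Gamma_{bc}(\nu)\,\gamma_a\gamma_b\gamma_c . \]
By~\eqref{Y}, $\Gamma/s$ is $O(\jy)$ and converges locally uniformly. Hence $|\theta_E|\leq Cs^2\jy^3$, and $\theta_E/s^2\to\theta(\beta H_W)$ weakly. Finally, \eqref{osc} gives $\kappa(H_j)\to\kappa(\beta H_W)+d$ with
\[ d=\frac32\,\frac{n-2}{n-1}\,(1-\beta)^2 . \]
Passing from $g_N$ to $g_N'$ changes the frame by $O_j(N^{-9})$ in $C^1$. This is $o(s^2)$, because $s\geq\omega N^{-2}$. Thus the profile is $(H,d)$ with $H=\beta H_W$. Either $H$ has non-zero linearized Weyl tensor, or $d>0$.

\medskip\noindent{\em Step 5: Conclusion.} Hypothesis (i) of Proposition~\ref{blowup} follows from~\eqref{conc}. By Lemma~\ref{compact} and scaling, the estimate in hypothesis (ii) holds with $\mu_j=O_j(\eps^{(n-1)/2})$. Since $n\geq6$,
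\[ \mu_j^q=O_j\big(\eps^{\frac{n(n-1)}{n+1}}\big)=O_j(\eps^{30/7})=o(s^2). \]
The proposition therefore yields a bubble $U$ with $Q_U(H)+d\Lambda^n/4n\leq0$.

Let $y_0$ be the center of $U$. The difference $H_W(y)-H_W(y-y_0)$ is affine in $y$. Hence, up to an affine term, $H$ is invariant under the reflections in the hyperplanes $y_i=(y_0)_i$ for $i=3,\ldots,n$. By Lemma~\ref{positive}, $Q_U(H)\geq0$, with strict inequality if the linearized Weyl tensor of $H$ is non-zero. In both Step~3 and Step~4 we thus obtain $Q_U(H)+d\Lambda^n/4n>0$. This contradiction proves part (i) of Theorem~\ref{main}. As shown in Section~\ref{sec2}, part (ii) follows. \QED

\end{document}
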